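\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathfrak A}
\newcommand{\HH}{\mathfrak H}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SR}{SR}

\begin{document}
\begin{center}
{\LARGE\bf Spectral Gap and Split Property\\[2pt]
of Quantum Spin Chains\\[4pt]
with Long Range Interactions}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract:}
We show that a gapped ground state of a quantum spin chain has bounded entanglement entropy and the split property when the pair interaction decays like $r^{-\alpha}$ with any $\alpha>1$. This was known for $\alpha>2$. For $k$-body interactions with $k\geq3$ we obtain the same conclusion for $\alpha>3/2$. Both exponents are optimal. As a corollary, the Lieb--Schultz--Mattis theorem holds in the same range. The entropy bound is valid for fermion chains as well.

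\section{Introduction.}\label{Intro}
In \cite{M2}, T.~Matsui proved that a pure state of a quantum spin chain with bounded entanglement entropy has the {\it split property}: up to quasi-equivalence, it is a product of states of the two half chains. Adapting the area law of M.~B.~Hastings \cite{H} to infinite volume, he concluded that every gapped ground state of a finite range interaction is split (see also \cite{U}). The purpose of this article is to determine how slowly the interaction may decay in this theorem.

T.~Kuwahara and K.~Saito \cite{KS} proved the area law for finite chains with interactions of order $r^{-\alpha}$, $\alpha>2$. R.~Liu, J.~Yi, S.~Zhou and L.~Zou \cite{LYZZ} obtained the area law, hence the split property, for infinite chains in the same range. For $\alpha\leq2$ the interaction across a cut is unbounded in general. For this reason $\alpha>2$ was expected in \cite{KS} to be optimal, and even a sub-volume bound for $\alpha\leq2$ was posed there as a problem. Recently D.~Kim and T.~Kuwahara \cite{KK} treated Kac normalized pair interactions, which on a chain means $\alpha<1$ and couplings that vanish as the volume grows. They obtained polylogarithmic entropy bounds from the observation, which we also use, that fluctuations in a gapped state depend on the square sum of the couplings.

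We will see that the threshold for pair interactions is $\alpha=1$. Thus the area law holds for every summable power law. If terms with three or more spins are allowed, the threshold is $\alpha=3/2$.

The key point is to remove the long range terms near a cut by an operator inequality, as they are not small in norm. We write each centered local observable as $b+b^*$, where $b$ stays on one side of the cut and almost annihilates the ground state. Completing squares, we dominate the long range terms by positive operators which do not cross the cut and have small expectation. The construction of $b$ needs a Lieb--Robinson bound with subexponential growth in time, which we prove first. The last step follows the method of approximate ground state projections \cite{ALV,AKLV} with the block geometry of \cite{KS}. We modify it so that a lower bound of the Hamiltonian takes over the role of its norm.

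\bigskip
We now fix notation, following \cite{BR}. Let $\A$ be the $C^*$-algebra $\bigotimes_{\Z}M_d(\mathbf C)$, let $\A_X$ be the subalgebra of observables in $X\subset\Z$, and let $\A_{loc}$ be the union of the $\A_X$ with $X$ finite. The restriction of a state $\varphi$ to $\A_X$ is $\varphi_X$, and for finite $X$ its von Neumann entropy is $S(\varphi_X)$. We put $L=(-\infty,0]$ and $R=[1,\infty)$.

An interaction is a family of selfadjoint elements $\Psi(X)\in\A_X$ indexed by finite sets, and $H=\sum_X\Psi(X)$ is the formal Hamiltonian. Translational invariance is not assumed. We always suppose that, for some $k$,
\begin{equation}\label{a1}
\Psi(X)=0\quad\mbox{if }|X|>k,\qquad \sup_x\sum_{X\ni x}\|\Psi(X)\|<\infty .
\end{equation}
Then $[H,Q]=\sum_X[\Psi(X),Q]$ converges for $Q\in\A_{loc}$, and the closure of $i[H,\cdot]$ generates the time evolution \cite[Theorem 6.2.4]{BR}.

\begin{df}
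A state $\varphi$ is a gapped ground state, with gap $\gamma>0$, if
\begin{equation}\label{a2}
\varphi(Q^*[H,Q])\geq\gamma\left(\varphi(Q^*Q)-|\varphi(Q)|^2\right),\qquad Q\in\A_{loc}.
\end{equation}
\end{df}
We let $\A$ act on the GNS space $\HH$ of such a state, with cyclic vector $\Omega$. We write $P_\xi$ for the projection onto a unit vector $\xi$. The generator $H_\varphi$ of the time evolution on $\HH$ satisfies $H_\varphi\Omega=0$ and $H_\varphi\geq\gamma(1-P_\Omega)$, and $\varphi$ is pure. Each $Q\in\A_{loc}$ preserves the domain of $H_\varphi$, and $[H_\varphi,Q]=[H,Q]$. There may be other ground states in other representations.

\begin{df}
A state has the split property if it is quasi-equivalent to a product of a state of $\A_L$ and a state of $\A_R$.
\end{df}

\begin{df}
The interaction has decay order $s$ if there is $J<\infty$ such that, for all $x\in\Z$,
\begin{equation}\label{a3}
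\Big(\sum_{y\neq x}(1+|x-y|)^{2s}\|\Psi(\{x,y\})\|^2\Big)^{1/2}
+\sum_{X\ni x,\ |X|\neq2}(1+\diam X)^s\|\Psi(X)\|\leq J .
\end{equation}
\end{df}
For $s>1/2$, the summability in (\ref{a1}) follows from (\ref{a3}) by the Schwarz inequality.

\begin{theorem}\label{main}
Let $\varphi$ be a gapped ground state of an interaction of decay order $s>1/2$. There is a constant $C$, depending only on $d,k,s,J,\gamma$, such that
$$S(\varphi_I)\leq C$$
for every finite interval $I$. Moreover, $\varphi$ has the split property.
\end{theorem}
The bound applies also to a finite chain with a unique gapped ground state, since we can extend that chain by uncoupled spins in a field.

The class of power law interactions considered in \cite{KS,LYZZ} is
\begin{equation}\label{a4}
\sup_x\|\Psi(\{x\})\|<\infty,\qquad
\sup_{x}\ \sup_{r\geq1}\ r^\alpha\sum_{X\ni x,\ \diam X=r}\|\Psi(X)\|<\infty .
\end{equation}
It has every decay order $s<\alpha-1$, and every decay order $s<\alpha-1/2$ if $k=2$.

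\begin{cor}\label{power}
Assume (\ref{a4}) with $k=2$ and $\alpha>1$, or with $k\geq3$ and $\alpha>3/2$. Then every gapped ground state has bounded entanglement entropy and the split property.
\end{cor}
None of these strict inequalities can be relaxed.

\begin{theorem}\label{sharp}
In each of the cases {\rm (i)} $k=2$, $\alpha=1$ and {\rm (ii)} $k=3$, $\alpha=3/2$, there is an interaction of decay order $1/2$ satisfying (\ref{a1}) and (\ref{a4}), with a gapped ground state which is not split and has unbounded entanglement entropy.
\end{theorem}

If the spin is a half-odd integer, a translationally invariant pure split state cannot be invariant under the group $\Z_2\times\Z_2$ of rotations by $\pi$ about the three axes (see \cite{OT}, and \cite{M1} for $SU(2)$). So Theorem \ref{main} gives the following Lieb--Schultz--Mattis theorem, which was proved for $\alpha>2$ in \cite{LYZZ}.

\begin{cor}
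Suppose that the spin is a half-odd integer and that the interaction has decay order $s>1/2$. Then no ground state invariant under translations and $\Z_2\times\Z_2$ is gapped.
\end{cor}

Finally, let $\A^F$ be the CAR algebra generated by $c_x$, $x\in\Z$, and let $\Theta$ be the parity automorphism, $\Theta(c_x)=-c_x$. For even interactions, (\ref{a1})--(\ref{a3}) keep their meaning.

\begin{theorem}\label{fermi}
Let $\varphi$ be a $\Theta$ invariant gapped ground state of an even interaction on $\A^F$ of decay order $s>1/2$. Then $S(\varphi_I)$ is bounded over all finite intervals, and $\A^F_L$ and $\A^F_R$ generate type I von Neumann algebras in the GNS representation.
\end{theorem}
This covers hopping and pairing amplitudes of order $r^{-\alpha}$ for all $\alpha>1$. For such terms the area law was proved in \cite{KS} for $\alpha>3/2$, and a violation at $\alpha=1$ appears in \cite{EO}.

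\medskip
In Section \ref{LR} we prove the Lieb--Robinson bound, and in Section \ref{Ann} we construct the operators $b$. The long range terms are removed in Section \ref{Rem}. Theorem \ref{main} is proved in Section \ref{Ent}, Theorem \ref{sharp} in Section \ref{Ex}, and Theorem \ref{fermi} in Section \ref{Fer}.

In Sections \ref{LR}--\ref{Ent} we assume, without loss of generality, that $1/2<s\leq1$ and $\gamma\leq1$, and we set
$$\eps=s-1/2 .$$
The letters $C,c$ denote positive constants which depend only on $d,k,s,J,\gamma$ and may change from line to line.

\section{Subexponential Lieb--Robinson Bound}\label{LR}
Let $B\subset\Z$ be finite. For $Y\subset B$ let $E_Y:\A_B\to\A_{B\setminus Y}$ be the normalized partial trace. As in \cite{DMTL}, we measure the dependence of $A\in\A_B$ on the site $x$ by
$$\delta_x(A)=\|A-E_xA\| .$$
The $E_x$ are commuting contractions and $E_Y=\prod_{x\in Y}E_x$. Hence
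\begin{equation}\label{b1}
\|A-E_YA\|\leq\sum_{x\in Y}\delta_x(A),\qquad
\|[Q,A]\|\leq2\|Q\|\sum_{x\in Y}\delta_x(A)\quad(Q\in\A_Y).
\end{equation}

By a {\it kernel} we mean a symmetric matrix $K=(K_{xy})_{x,y\in B}$ with non-negative entries. Set
$$|K|=\max_x\sum_yK_{xy},\qquad
\|K\|_s=\max_x\Big(\sum_y(1+|x-y|)^{2s}K_{xy}^2\Big)^{1/2}.$$
The norm of $K$ on $\ell^2(B)$ is at most $|K|$, and $|K|\leq C\|K\|_s$ because $s>1/2$. From $(1+|x-z|)^s\leq(1+|x-y|)^s+(1+|y-z|)^s$ we get
\begin{equation}\label{b2}
\|KK'\|_s\leq\|K\|_s|K'|+|K|\,\|K'\|_s .
\end{equation}
We say that $K$ {\it controls} an automorphism $\omega$ of $\A_B$ if
$$\delta_x(\omega(A))\leq\sum_yK_{xy}\delta_y(A)\qquad\mbox{for all }x\in B,\ A\in\A_B .$$

\begin{lmm}\label{sat}
If $K$ controls $\omega$, so does the kernel $\overline K_{xy}=\min(K_{xy},2)$. If $\|K\|_s\leq a$ with $a\geq1$, then $|\overline K|\leq Ca^\theta$, where $\theta=1/(1+\eps)$.
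\end{lmm}
{\it Proof:} Fix $x$ and put $Y=\{y:K_{xy}>2\}$. We have $\delta_y(E_YA)=0$ for $y\in Y$, and $\delta_y(E_YA)\leq\delta_y(A)$ for all $y$. By (\ref{b1}),
$$\delta_x(\omega(A))\leq2\|A-E_YA\|+\delta_x(\omega(E_YA))
\leq2\sum_{y\in Y}\delta_y(A)+\sum_{y\notin Y}K_{xy}\delta_y(A).$$
This is the first claim. For $r\geq1$, we bound $\overline K_{xy}$ by $2$ when $|x-y|\leq r$ and use the Schwarz inequality for the other terms. This gives $|\overline K|\leq C(r+ar^{-\eps})$. Take $r=a^\theta$.
{\it End of Proof.}

\begin{pro}\label{lr}
Let $h=\sum_{X\subset B}\Phi(X)$ with selfadjoint $\Phi(X)\in\A_X$, and let $M$ be a kernel with $\sum_{X\ni x,y}\|\Phi(X)\|\leq M_{xy}$ for all $x,y$. Put $\kappa=\log_2(1+\theta)<1$. For $t\geq0$ there are kernels $K_t$, piecewise constant in $t$, such that $K_t$ controls $A\mapsto A(u)=e^{iuh}Ae^{-iuh}$ for all $|u|\leq t$, and
$$\|K_t\|_s\leq\exp\left(C'(1+t^\kappa)\right).$$
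Here $C'$ depends only on $s$ and on an upper bound for $\|M\|_s$.
\end{pro}
{\it Proof:} Let $h_x=\sum_{X\ni x}\Phi(X)$. As $E_x$ commutes with $[h-h_x,\cdot]$, the function $f(u)=(1-E_x)A(u)$ satisfies
$$f'(u)=i[h-h_x,f(u)]+i(1-E_x)[h_x,A(u)] .$$
The first term generates an isometric flow. By (\ref{b1}), the second has norm at most $4\sum_yM_{xy}\delta_y(A(u))$. By iteration of the resulting integral inequality, $K^{(0)}=e^{4M}$ controls the evolution for $|u|\leq1$. From (\ref{b2}) we have $\|M^n\|_s\leq n|M|^{n-1}\|M\|_s$, which bounds $\|K^{(0)}\|_s$.

Define $K^{(n+1)}$ as the square of the matrix $\overline{K^{(n)}}$. By Lemma \ref{sat} and induction, $K^{(n)}$ controls the evolution for $|u|\leq2^n$. Put $a_n=\max(1,\|K^{(n)}\|_s)$. Lemma \ref{sat} and (\ref{b2}) give $a_{n+1}\leq Ca_n^{1+\theta}$. Hence $\ln a_n\leq C'(1+\theta)^n=C'2^{n\kappa}$. We take $K_t=K^{(n)}$ with the least $n\geq0$ such that $2^n\geq t$.
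{\it End of Proof.}

\begin{rmk}
For $A\in\A_{\{x\}}$ and $A'\in\A_{\{y\}}$ of norm one we obtain
$$\|[A(t),A']\|\leq4e^{C'(1+|t|^\kappa)}(1+|x-y|)^{-s},$$
whereas the bound of Hastings and Koma \cite{HK} grows exponentially in $t$. Stretched exponential growth occurs for a similar reason in long range first passage percolation \cite{CD}, which suggested the argument.
\end{rmk}

\section{Local Annihilation Operators}\label{Ann}
From here to the end of Section \ref{Ent}, $\varphi$ is as in Theorem \ref{main}. We write $\widehat Q=Q-\varphi(Q)$.

Fix a basis $1,\sigma^1,\dots,\sigma^{d^2-1}$ of $M_d(\mathbf C)$ consisting of selfadjoint matrices of norm one. A {\it word} $P$ is a product of operators $\sigma^\mu_x$ at distinct sites. Its support is $X_P$, and $D_P=\diam X_P$. The product of its factors in a set $B$ is $P_B$. We call $P$ a {\it pair word} if $|X_P|=2$, and a {\it higher word} if $|X_P|\geq3$.

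Expanding each $\Psi(X)$ and dropping scalars, we write $H=\sum_Pc_PP$ with real coefficients, $|c_P|\leq C\sum_{X\supset X_P}\|\Psi(X)\|$. Since an $\ell^1$ bound implies an $\ell^2$ bound, (\ref{a3}) gives, for every $x$,
\begin{equation}\label{c1}
\sum_{X_P\ni x,\ |X_P|=2}(1+D_P)^{2s}c_P^2\leq C,\qquad
\sum_{X_P\ni x,\ |X_P|\neq2}(1+D_P)^s|c_P|\leq C .
\end{equation}
In particular $M_{xy}=\sum_{X_P\ni x,y}|c_P|$ satisfies $\|M\|_s\leq C$.

The next lemma is a weighted form of a known concentration property of gapped states (cf.\ \cite{KAAV}). We prove it by the iteration of Gromov and Milman \cite{GM}.

\begin{lmm}\label{conc}
Let $F=\sum_yf_y$, where $f_y\in\A_{\{y\}}$ is selfadjoint, $\varphi(f_y)=0$ and $\sum_y\|f_y\|<\infty$. Set $\nu(F)^2=\sum_y\|f_y\|^2$. For every $\tau\geq0$, the positive part of $F^2-\tau^2\nu(F)^2$ satisfies
$$\varphi\left((F^2-\tau^2\nu(F)^2)_+\right)\leq Ce^{-c\tau}\nu(F)^2 .$$
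In particular $\|F\Omega\|\leq C\nu(F)$.
\end{lmm}
{\it Proof:} It suffices to show that $Z(t)=\varphi(e^{tF})\leq C$ for $|t|\leq c$, when the sum is finite and $\nu(F)\leq1$. Let $|t|\leq1$ and $Q=e^{tF/2}$. For a word $P$,
$$[Q,[P,Q]]=Q\,(2P-QPQ^{-1}-Q^{-1}PQ)\,Q .$$
The $f_y$ commute, so in the middle factor we may replace $F$ by $F_P=\sum_{y\in X_P}f_y$. If $|X_P|\leq k$, this factor therefore has norm at most
$$2\left(\cosh(t\|F_P\|)-1\right)\leq Ct^2\sum_{y\in X_P}\|f_y\|^2 .$$
We multiply by $|c_P|$ and sum over $P$. Since $\varphi(Q[H,Q])=\frac12\varphi([Q,[H,Q]])$, the gap condition (\ref{a2}) yields $Z(t)-Z(t/2)^2\leq Ct^2Z(t)$. For $|t|\leq c$ this implies $\ln Z(t)\leq2\ln Z(t/2)+Ct^2$. We iterate, and note that $2^n\ln Z(2^{-n}t)\to t\varphi(F)=0$. The result is $\ln Z(t)\leq Ct^2$.
{\it End of Proof.}

\begin{pro}\label{ann}
Let $B$ be a union of at most two finite intervals. There are numbers $u_x\geq0$ $(x\in B)$ with $\sum_xu_x^2\leq C$, and for each word $P$ supported in $B$ an operator $b_P\in\A_B$, such that
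\begin{equation}\label{c2}
b_P+b_P^*=\widehat P,\qquad\|b_P\Omega\|\leq\sum_{x\in X_P}u_x .
\end{equation}
\end{pro}
{\it Proof:} Let $r_x=\dist(x,B^c)$ and $\rho_x=r_x^{-s}$. Each value of $r_x$ occurs at most four times, so $\sum_{x\in B}\rho_x^2\leq C$. Summing over the words $Q$ which meet $B$, we define
$$h=\sum_Qc_Q\,\varphi(Q_{B^c})\,Q_B,\qquad U=\sum_Qc_Q\,Q_B\,\widehat{Q_{B^c}} .$$
Then $[H,A]=[h+U,A]$ for $A\in\A_B$. Proposition \ref{lr} applies to $h$, with the above $M$ restricted to $B$. We claim that
\begin{equation}\label{c3}
\|[U,A]\Omega\|\leq C\sum_{x\in B}\rho_x\delta_x(A),\qquad A\in\A_B .
\end{equation}
Only words meeting both $B$ and $B^c$ contribute to $U$, and for these $D_Q\geq r_x$ whenever $x\in X_Q\cap B$. The pair words add up to $\sum_{x\in B,\mu}\sigma_x^\mu F_{x\mu}$, where $F_{x\mu}\in\A_{B^c}$ is as in Lemma \ref{conc}, and $\nu(F_{x\mu})\leq C\rho_x$ by (\ref{c1}). Thus
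$$\|[\sigma^\mu_xF_{x\mu},A]\Omega\|=\|[\sigma^\mu_x,A]F_{x\mu}\Omega\|\leq C\rho_x\delta_x(A).$$
A higher word $Q$ contributes at most $4|c_Q|\sum_{x\in X_Q\cap B}\delta_x(A)$. By (\ref{c1}), the sum of $|c_Q|$ over those containing $x$ is at most $C\rho_x$. This proves (\ref{c3}).

Set $P(t)=e^{ith}\widehat Pe^{-ith}$. We have
$$\frac{d}{dv}\,e^{i(t-v)H_\varphi}P(v)\Omega=-ie^{i(t-v)H_\varphi}[U,P(v)]\Omega .$$
Moreover $\delta_y(\widehat P)\leq2$, and $\delta_y(\widehat P)=0$ for $y\notin X_P$. Hence (\ref{c3}) and Proposition \ref{lr} give
\begin{equation}\label{c4}
\|P(t)\Omega-e^{itH_\varphi}\widehat P\Omega\|\leq C|t|\sum_{y\in X_P}(K_{|t|}\rho)_y .
\end{equation}

We now apply a filter function of the kind used in quasi-adiabatic continuation \cite{BMNS}. Fix $\kappa'=(1+\kappa)/2$. Let $a_j=aj^{-1/\kappa'}$, with $a$ chosen so that $\sum_{j\geq1}a_j=\gamma/2$, and put
$$w(t)=\prod_{j\geq1}\frac{\sin a_jt}{a_jt}.$$
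Counting the factors with $a_j|t|\geq e$, we see that $|w(t)|\leq C\exp(-c|t|^{\kappa'})$. Also, $w$ is the characteristic function of a symmetric random variable $Y$ with $|Y|\leq\gamma/2$. Thus $w(t)\sin tE$ is the mean of $\sin t(E+Y)$. The partial integrals of the Dirichlet integral are uniformly bounded, so
\begin{equation}\label{c5}
\int_0^\infty w(t)\frac{\sin tE}{t}\,dt=\frac\pi2\qquad(E\geq\gamma).
\end{equation}
Define
$$b_P=\frac12\widehat P+\frac{i}{2\pi}\int_0^\infty w(t)\,\frac{P(t)-P(-t)}{t}\,dt\ \in\A_B .$$
The integral is selfadjoint, so $b_P+b_P^*=\widehat P$. The vector $\widehat P\Omega$ is orthogonal to $\Omega$. By (\ref{c5}) and the spectral theorem, the expression for $b_P\Omega$ becomes zero if we replace $P(\pm t)\Omega$ by $e^{\pm itH_\varphi}\widehat P\Omega$. Therefore (\ref{c4}) gives (\ref{c2}) with
$$u=C\int_0^\infty|w(t)|\,K_t\rho\;dt .$$
Finally $\|u\|_{\ell^2}\leq C\|\rho\|_{\ell^2}\int_0^\infty|w(t)|\,|K_t|\,dt\leq C$, because $\kappa<\kappa'$.
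{\it End of Proof of Proposition \ref{ann}.}

\medskip
We use these operators through the following inequality. Let $T$ be selfadjoint and commute with $\A_B$, and let $\lambda>0$. Expanding $(\lambda b_P\mp T)^*(\lambda b_P\mp T)\geq0$, we obtain
\begin{equation}\label{c6}
\pm\widehat P\,T\leq\lambda\,b_P^*b_P+\lambda^{-1}T^2 .
\end{equation}

\section{Removal of Long Range Terms}\label{Rem}
Fix a finite interval $I$ and integers $q,N$ with $1\leq q\leq N$ and $N\geq2$. Put $l=\lceil N^{2/\eps}\rceil$. We divide $\Z$ into the {\it layers}
$$B_0=I,\qquad B_j=\{x:(j-1)l<\dist(x,I)\leq jl\}\quad(0<j<q),\qquad B_q=\Lambda^c,$$
where $\Lambda=B_0\cup\dots\cup B_{q-1}$ is finite. Accordingly
$$\HH=\HH_0\otimes\dots\otimes\HH_q ,$$
where $\A_{B_j}$ acts on $\HH_j$, and $\dim\HH_j=d^{|B_j|}$ for $j<q$. An operator is {\it layerwise} if it is a sum $\sum_jW_j$ with $W_j$ selfadjoint on $\HH_j$.

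We apply Proposition \ref{ann} to each finite layer. For $x\in\Lambda$, let $u_x$ and $r_x$ refer to the layer containing $x$. Then
\begin{equation}\label{d1}
\sum_{x\in\Lambda}u_x^2\leq Cq,\qquad
\sum_{x\in\Lambda}\max(a,r_x)^{-2s}\leq Cq\,a^{-2\eps}\quad(a\geq1).
\end{equation}

Suppose that a word $P$ meets at least two layers. Then it meets $\Lambda$, and $D_P\geq r_x$ for all $x\in X_P\cap\Lambda$. Expand the product
$$P=\prod_j\left(\varphi(P_{B_j})+\widehat{P_{B_j}}\right)$$
and let $P^\sharp$ be the sum of the terms with at least two centered factors. Note that $P-P^\sharp$ is layerwise. Summing over such words, we define the norm convergent series
$$V(a,a')=\sum_{a<D_P\leq a'}c_PP^\sharp .$$
The operator $H_\varphi-\sum_{X_P\cap\Lambda\neq\emptyset}c_PP$ commutes with the unitaries of $\A_\Lambda$, so it acts on $\HH_q$ alone. It follows that $H_\varphi-V(0,\infty)$ is layerwise and bounded below.

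\begin{lmm}\label{form}
Let $1\leq a<a'\leq\infty$, $\lambda>0$ and $\tau\geq0$. Put $q'=1$ if $a'\leq l$, and $q'=q$ otherwise. There is a bounded positive layerwise operator $W$ such that
\begin{align*}
\pm V(a,a')&\leq W+C\lambda^{-1}(1+\tau^2)\,q\,a^{-2\eps},\\
\varphi(W)&\leq C\lambda\,qq'+C\lambda^{-1}e^{-c\tau}q\,a^{-2\eps}.
\end{align*}
\end{lmm}
{\it Proof:} We group the pair words according to the factor in the lower layer and the index of the other layer. Their contribution to $V(a,a')$ is then
$$\sum_{i<j}\ \sum_{x\in B_i}\sum_\mu\widehat{\sigma^\mu_x}\,F_{x\mu j},$$
with $F_{x\mu j}\in\A_{B_j}$ as in Lemma \ref{conc}. By (\ref{c1}),
$$\sum_{\mu,j}\nu(F_{x\mu j})^2\leq C\max(a,r_x)^{-2s}.$$
If $a'\leq l$, only $j=i+1$ occurs. Thus in all cases at most $q'$ values of $j$ occur for each $x$. For $b=b_{\sigma_x^\mu}$ and $F=F_{x\mu j}$, (\ref{c6}) implies
$$\pm\widehat{\sigma^\mu_x}F\leq\lambda\,b^*b+\lambda^{-1}\left(F^2-\tau^2\nu(F)^2\right)_++\lambda^{-1}\tau^2\nu(F)^2 .$$
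The first two terms on the right are positive and each acts in one layer. We put them in $W$. By (\ref{c2}), Lemma \ref{conc} and (\ref{d1}), their expectations and the scalar terms add up to at most the stated bounds.

For a higher word, $P^\sharp$ has at most $2^k$ terms. We write each as $\widehat{P_{B_i}}T$, where $i<q$ is the lowest layer with a centered factor. Here $T$ is selfadjoint, commutes with $\A_{B_i}$, and $\|T\|\leq2^k$. We apply (\ref{c6}) with $\lambda D_P^s$ in place of $\lambda$, put the $b^*b$ term in $W$, and bound $T^2$ by $4^k$. By (\ref{c1}), (\ref{c2}) and (\ref{d1}), the expectation added to $\varphi(W)$ is at most
$$C\lambda\sum_P|c_P|D_P^s\sum_{x\in X_P\cap\Lambda}u_x^2\leq C\lambda q .$$
The scalar terms add up to at most
$$C\lambda^{-1}\sum_P|c_P|D_P^{-s}
\leq C\lambda^{-1}\sum_{x\in\Lambda}\max(a,r_x)^{-2s}\sum_{X_P\ni x}|c_P|D_P^s
\leq C\lambda^{-1}q\,a^{-2\eps}.$$
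In both displays $P$ runs over the higher words occurring in $V(a,a')$.
{\it End of Proof.}

\begin{pro}\label{cut}
There is a selfadjoint operator $G=G_0+V$ on the domain of $H_\varphi$ with the following properties.
\begin{description}
\item[(i)] $G_0$ is layerwise and bounded below.
\item[(ii)] $V=V_1+\dots+V_q$, where $V_j$ is a sum of at most $N^C$ product operators on $\HH_{j-1}\otimes\HH_j$, and $\|V\|\leq N^C$.
\item[(iii)] $G\geq H_\varphi$ and $(\Omega,G\Omega)\leq Cq/N$.
\item[(iv)] $G\pm3V\geq-CqN^{1-\eps/2}$.
\end{description}
\end{pro}
{\it Proof:} Put $V=V(0,l)$. A word occurring in $V$ meets exactly two layers, which are adjacent, and $P^\sharp$ is a product operator. The word has diameter at most $l$ and contains one of the at most $4ql$ sites of $\Lambda$ with $r_x\leq l$. So there are at most $N^C$ such words, and (ii) follows.

Apply Lemma \ref{form} with $(a,a')=(l,\infty)$, $\lambda=l^{-\eps}$ and $\tau=0$. Absorbing the scalar, we get a positive layerwise $W'$ with
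$$V(l,\infty)\leq W',\qquad\varphi(W')\leq Cq^2l^{-\eps}\leq Cq/N .$$
Apply it again with $(a,a')=(N^{1/2},l)$, $\lambda=1/N$ and $\tau=N^{\eps/4}$. Since
$$\|V(0,a)\|\leq C\sum_{x\in\Lambda,\ r_x\leq a}M_{xx}\leq CqN^{1/2},$$
we get a positive layerwise $W''$ with
$$\pm V\leq W''+CqN^{1-\eps/2},\qquad\varphi(W'')\leq Cq/N .$$
Now set
$$G=H_\varphi-V(l,\infty)+W'+3W'' .$$
Then $G_0=G-V$ satisfies (i), and $G\geq H_\varphi+3W''$. This gives (iv) and the first part of (iii). Lemma \ref{form} also gives $-V(l,\infty)\leq W'$, so $(\Omega,G\Omega)\leq2\varphi(W')+3\varphi(W'')\leq Cq/N$.
{\it End of Proof.}

\section{Boundedness of Entanglement Entropy}\label{Ent}
For a vector or an operator, $\SR(\cdot)$ denotes the least number of elementary tensors needed to express it in $\HH_0\otimes(\HH_1\otimes\dots\otimes\HH_q)$. This Schmidt rank refers to the cut between $I$ and $I^c$, and does not depend on $q$ or $N$.

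\begin{pro}\label{agsp}
There is a constant $C_0\geq2$ with the following property. If $N\geq C_0q$, there are a unit vector $\Xi$ and operators $A_m$ $(m\geq1)$ such that
\begin{align}
\|P_\Xi-P_\Omega\|&\leq C(q/N)^{1/2},\label{e1}\\
\|A_m-P_\Xi\|&\leq3\exp\left(-c\,m\,(qN^{1-\eps/2})^{-1/2}\right),\label{e2}\\
\ln\SR(A_m)&\leq C\left\{(q-1)l+(q+m/q)\ln(Nm)\right\}.\label{e3}
\end{align}
\end{pro}
{\it Proof:} Take $G$ from Proposition \ref{cut}. Let $\eta=Cq/N\geq1/N$ be the bound in (iii). We choose $C_0$ so that $\eta\leq\gamma/4$.

{\it Step 1: Energy cutoff.} Write $G_0=e_0+\sum_jg_j$, where $g_j$ acts on $\HH_j$ and the bottom of its spectrum is $0$. By (iii), $|e_0|\leq\|V\|+1$. Let $\Pi$ be the tensor product of the spectral projections of the $g_j$ for an interval $[0,\vartheta]$. It commutes with $G_0$, and $1-\Pi\leq(G_0-e_0)/\vartheta$. Hence
$$\|\Omega-\Pi\Omega\|^2\leq N^C/\vartheta,\qquad
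(\Pi\Omega,G\Pi\Omega)\leq\eta+2\|e_0+V\|\,\|\Omega-\Pi\Omega\| .$$
Let $\vartheta$ be a sufficiently large fixed power of $N$. Then $\Pi\Omega/\|\Pi\Omega\|$ has energy at most $2\eta$.

We denote compression to $\Pi\HH$ by a prime. This space is again a tensor product over the layers, properties (i), (ii) and (iv) persist, and $\|G'\|\leq N^C$. For unit vectors $\xi\in\Pi\HH$, (iii) gives
$$(\xi,G'\xi)\geq\gamma\left(1-|(\Omega,\xi)|^2\right).$$
So the spectrum of $G'$ below $\gamma$ consists of one simple eigenvalue $e_1\in[0,2\eta]$. Its unit eigenvector $\Xi$ satisfies $1-|(\Omega,\Xi)|^2\leq2\eta/\gamma$, which is (\ref{e1}). We construct $A_m$ on $\Pi\HH$ and extend it by zero. This does not change its Schmidt rank.

{\it Step 2: Expansion in the coupling.} For complex $z$ put $G(z)=G_0'-e_1+zV'$. By (iv), there are $\beta=CqN^{1-\eps/2}\geq1$ and a positive integer $p\leq N^C$ such that
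$$\tfrac12\left(G(z)+G(z)^*\right)\geq-\beta,\qquad\|G(z)\|^2\leq p\qquad(|z|\leq2).$$
Consequently $\|1-G(z)/(\beta p)\|^2\leq1+3/p$, and
$$Y(z)=\Big(1-\frac{G(z)}{\beta p}\Big)^p\quad\mbox{satisfies}\quad\|Y(z)\|\leq e^{3/2}\qquad(|z|\leq2).$$
The selfadjoint operator $Y(1)$ fixes $\Xi$. On the orthogonal complement of $\Xi$ its spectrum lies in $[0,y]$, where $y=e^{-\gamma/(2\beta)}\geq e^{-1/2}$. With the Chebyshev polynomial $T_m$, set
$$A(z)=T_m(Y(z)/y)\,/\,T_m(1/y).$$
We have $|T_m|\leq1$ on $[0,1]$, and $T_m(1+x)\geq\frac12(1+\sqrt{2x})^m$ for $x\geq0$. Thus
$$\|A(1)-P_\Xi\|\leq2\exp(-cm\beta^{-1/2}).$$
The absolute values of the coefficients of $T_m$ add up to at most $3^m$, and $T_m(1/y)\geq1$. So $\|A(z)\|\leq(3e^2)^m\leq2^{5m}$ for $|z|\leq2$. By the Cauchy estimate, the coefficient of $z^n$ in $A(z)$ has norm at most $2^{5m-n}$. Let $A_m$ be the sum of these coefficients over $n\leq7m$. Then $\|A_m-A(1)\|\leq4^{-m}$, and (\ref{e2}) follows.

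{\it Step 3: Schmidt rank.} We count as in \cite{AKLV}. We have $A(z)=f(G_0'+zV')$ for a polynomial $f$ of degree $mp$. Expand
$$f\Big(G_0'+\sum_{j=1}^qz_jV_j'\Big)=\sum_{\mathbf n}z_1^{n_1}\cdots z_q^{n_q}\,A^{\mathbf n}.$$
Then $A_m$ is the sum of the $A^{\mathbf n}$ with $\sum_jn_j\leq7m$. There are at most $(7m+1)^q$ of them. Fix one, and choose $j$ with $n=n_j\leq7m/q$.

Let the variables $z_i$, $i\neq j$, run over the $(mp+1)$-th roots of unity. By Fourier inversion, $A^{\mathbf n}$ is a linear combination of $(mp+1)^{q-1}$ operators, each of which is the coefficient of $z_j^n$ in some $f(G_-+G_++z_jV'_j)$. Here $G_-$ acts on the layers below $j$, and $G_+$ on the others. Such a coefficient is a linear combination of at most $(mp+1)^{2n+2}$ monomials
$$G_-^{a_0}G_+^{a_0'}\,V_j'\,G_-^{a_1}G_+^{a_1'}\cdots V_j'\,G_-^{a_n}G_+^{a_n'} .$$
By (ii), each monomial is a sum of at most $N^{Cn}$ elementary tensors for the cut between the layers $j-1$ and $j$. Each of these tensors has Schmidt rank at most $\dim(\HH_1\otimes\dots\otimes\HH_{j-1})^2\leq d^{4(q-1)l}$ for the cut between $I$ and $I^c$. The product of all these counts gives (\ref{e3}).
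{\it End of Proof of Proposition \ref{agsp}.}

\medskip
We need a variant of the bootstrapping lemma of \cite{ALV} in which $A$ is not required to fix $\Xi$.

\begin{lmm}\label{boot}
Suppose that $\SR(A)\leq D$ and $\|A-P_\Xi\|\leq\Delta\leq1/(8\sqrt D)$. Then there is a unit product vector $\xi$ with $(\Xi,\xi)\geq1/(4\sqrt D)$.
\end{lmm}
{\it Proof:} Let $\Xi=\sum_i\mu_i\xi_i$ be the Schmidt decomposition, with unit product vectors $\xi_i$ and $\mu_1\geq\mu_2\geq\dots>0$. If $\SR(\zeta)\leq D$, the duality between the operator norm and the trace norm gives
$$\Big|\Big(\sum_{j\geq i}\mu_j\xi_j,\zeta\Big)\Big|\leq\mu_i\sqrt D\,\|\zeta\| .$$
The vectors $A\xi_i$ and $A^*\xi_i$ have Schmidt rank at most $D$ and norm at most $\mu_1+\Delta$. Therefore
\begin{align*}
1-\Delta\leq|(\Xi,A\Xi)|
&\leq\sum_i\mu_i\Big|\Big(\sum_{j\geq i}\mu_j\xi_j,A\xi_i\Big)\Big|
+\sum_i\mu_i\Big|\Big(A^*\xi_i,\sum_{j>i}\mu_j\xi_j\Big)\Big|\\
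&\leq2\sqrt D\,(\mu_1+\Delta).
\end{align*}
Hence $\mu_1\geq1/(4\sqrt D)$, and we take $\xi=\xi_1$.
{\it End of Proof.}

\bigskip\noindent
{\it Proof of Theorem \ref{main}}

First we find a unit vector $\zeta$ with
\begin{equation}\label{e4}
\SR(\zeta)\leq C,\qquad|(\Omega,\zeta)|\geq1/2 .
\end{equation}
Let $q\geq2$ and $N=C_1q$, where the integer $C_1\geq C_0$ makes the right side of (\ref{e1}) at most $1/2$. Then $|(\Omega,\Xi)|\geq\sqrt3/2$. For $m=q^2l$, both $N$ and $m$ are at most $q^C$, and (\ref{e2}), (\ref{e3}) become
$$\|A_m-P_\Xi\|\leq3\exp\left(-c\,ql\cdot q^{\eps/4}\right),\qquad
\ln\SR(A_m)\leq C\,ql\cdot\ln q .$$
Thus Lemma \ref{boot} applies when $q$ is a sufficiently large constant. We fix such a $q$ and obtain a unit product vector $\xi$ with $\mu=(\Xi,\xi)\geq c$. The vector $\Xi$ does not depend on $m$, so we can choose a larger constant $m$ with $\|A_m-P_\Xi\|\leq\mu/10$. Then $\|\mu^{-1}A_m\xi-\Xi\|\leq1/10$, and $\zeta=A_m\xi/\|A_m\xi\|$ satisfies (\ref{e4}).

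Next we use Proposition \ref{agsp} with $q=1$, $N=4^n\geq C_0$ and $m=2^n$. It gives an operator $A$ with
$$\|A-P_\Omega\|\leq C2^{-n}+3\exp(-c\,2^{n\eps/2})\leq C2^{-n},\qquad\ln\SR(A)\leq Cn2^n .$$
By (\ref{e4}), the vector $A\zeta/(\Omega,\zeta)$ lies within $C2^{-n}$ of $\Omega$. Its Schmidt rank is at most $D_n=\lceil\exp(Cn2^n)\rceil$. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of the density matrix of $\varphi_I$. The best approximation of given rank is the truncated Schmidt decomposition, so
$$\sum_{i>D_n}\lambda_i\leq C4^{-n}.$$
After enlarging the last constant, this holds for all $n\geq0$. Put $D_{-1}=0$ and $p_n=\sum_{D_{n-1}<i\leq D_n}\lambda_i$. Then $p_n\leq C4^{-n}$, and
$$S(\varphi_I)\leq\sum_{n\geq0}\left(p_n\ln D_n-p_n\ln p_n\right)\leq C .$$
No constant depends on $I$.

The split property now follows from the theorem of \cite{M2} on pure states with bounded entanglement entropy. We recall a short argument (cf.\ \cite[Section 2]{M2}). Since $\varphi$ is pure, $\varphi$ and $\varphi_L\otimes\varphi_R$ are factor states. If they were not quasi-equivalent, they would be disjoint. There would then be local projections whose expectations tend to $1$ in the first state and to $0$ in the second. By monotonicity, the relative entropy of the two states on $[-n,n]$ would be unbounded. But it equals
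$$S(\varphi_{[-n,0]})+S(\varphi_{[1,n]})-S(\varphi_{[-n,n]})\leq2C .$$
{\it End of Proof of Theorem \ref{main}.}

\section{Gapped Ground States without Split Property}\label{Ex}
To prove Theorem \ref{sharp}, we place a fixed amount of entanglement across the origin at each of infinitely many length scales. Related finite volume examples appear in \cite{KK}.

Let $d=2$. Write $a_x=|0\rangle\langle1|$ at the site $x$, and put $n_x=a_x^*a_x$ and $\sigma_x=a_x+a_x^*$. For $\ell=4,4^2,4^3,\dots$ consider the mutually disjoint intervals
$$X_\ell=[-2\ell,-\ell-1],\qquad Y_\ell=[\ell+1,2\ell],\qquad Z_\ell=[2\ell+1,3\ell].$$
We set $H=\sum_xn_x+g\sum_\ell U_\ell$ with $g=1/8$, where in the two cases
\begin{align*}
\mbox{(i)}\quad&U_\ell=\ell^{-1}\sum_{x\in X_\ell}\sum_{y\in Y_\ell}\sigma_x\sigma_y,\\
\mbox{(ii)}\quad&U_\ell=\ell^{-3/2}\sum_{y\in Y_\ell}\sum_{z\in Z_\ell}\sigma_{-y}\sigma_y(1-n_z).
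\end{align*}
Each site belongs to at most $\ell$ terms of $U_\ell$, and these have diameter at most $5\ell$. A term is determined by one of its sites together with its diameter. So (\ref{a1}) and (\ref{a4}) hold with the stated $k$ and $\alpha$, and (\ref{a3}) holds with $s=1/2$.

\medskip\noindent
{\it Proof of Theorem \ref{sharp}}

Fix $\ell$, and let $\mathcal N$ be the sum of $n_x$ over the cluster $X_\ell\cup Y_\ell\cup Z_\ell$. We claim that
\begin{equation}\label{f1}
\pm U_\ell\leq2\mathcal N+2 .
\end{equation}
In case (i), put $D=\ell^{-1/2}\sum_{x\in X_\ell}a_x$. Then $D^*D\leq\sum_{X_\ell}n_x$ and $[D,D^*]\leq1$. Hence $(D+D^*)^2\leq4\sum_{X_\ell}n_x+2$. The same holds on $Y_\ell$, and $\pm U_\ell$ is bounded by the mean of the two squares.

In case (ii), put $D=\ell^{-1/2}\sum_{y\in Y_\ell}a_{-y}a_y$. Then $\pm(D+D^*)\leq D^*D+1\leq\mathcal N+1$. Also $\pm(a_{-y}^*a_y+a_y^*a_{-y})\leq n_{-y}+n_y$. Hence $\pm\ell^{-1/2}\sum_y\sigma_{-y}\sigma_y\leq2\mathcal N+1$. The remaining factor $\ell^{-1}\sum_z(1-n_z)$ commutes with both sides and lies between $0$ and $1$. This proves (\ref{f1}).

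It follows that $H_\ell=\mathcal N+gU_\ell\geq\frac34\mathcal N-\frac14$. So the second eigenvalue of $H_\ell$, counted with multiplicity, is at least $1/2$. Let $\xi_0$ be the unit vector with $\mathcal N\xi_0=0$. In both cases $\chi=U_\ell\xi_0$ is a unit vector with exactly two excitations, one in $X_\ell$ and one in $Y_\ell$. By (\ref{f1}), $(\chi,H_\ell\chi)\leq3$. The trial vector $\xi_0-g\chi/3$ then shows that the lowest eigenvalue satisfies $e_\ell\leq-g^2/4$. Thus $H_\ell$ has a unique ground state vector $\psi_\ell$ and gap at least $1/2$.

From $(\psi_\ell,H_\ell\psi_\ell)\leq0$ we get $(\psi_\ell,\mathcal N\psi_\ell)\leq1/3$, so $|(\xi_0,\psi_\ell)|^2\geq2/3$. The eigenvalue equation gives $g(\chi,\psi_\ell)=e_\ell(\xi_0,\psi_\ell)$. Hence $|(\chi,\psi_\ell)|^2\geq g^2/24$.

Let $\varphi$ be the product of the vector states $\psi_\ell$ and of $|0\rangle$ on all other sites. It satisfies (\ref{a2}) with $\gamma=1/2$. Put
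$$\Gamma_\ell=\prod_{x\in X_\ell}(1-2n_x),\qquad\Gamma_\ell'=\prod_{y\in Y_\ell}(1-2n_y).$$
The product $\Gamma_\ell\Gamma'_\ell$ commutes with $H_\ell$ and fixes $\xi_0$, so it fixes $\psi_\ell$. By the above estimates, the probability $p$ of $\Gamma_\ell=-1$ lies in $[g^2/24,1/3]$. Therefore
$$\varphi(\Gamma_\ell\Gamma'_\ell)-\varphi(\Gamma_\ell)\varphi(\Gamma'_\ell)=4p(1-p)\geq g^2/9$$
for all $\ell$. On the other hand, the restrictions of two quasi-equivalent factor states to $[-n,n]^c$ approach each other in norm as $n\to\infty$ \cite[Corollary 2.6.11]{BR}. If $\varphi$ were split, the left side would tend to $0$. So $\varphi$ is not split, and by the theorem of \cite{M2} its entanglement entropy is unbounded.
{\it End of Proof of Theorem \ref{sharp}.}

\begin{rmk}
These examples are not translationally invariant, and we do not decide the optimal exponents under that assumption. For $k\geq3$ one may also replace (\ref{a4}) by the condition $\sum_{X\ni x,y}\|\Psi(X)\|\leq J(1+|x-y|)^{-\alpha}$ of \cite{HK}. Theorem \ref{main} then applies for $\alpha>3/2$, but example (ii) is not in that class, and we leave the range $1<\alpha\leq3/2$ open for it.
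\end{rmk}

\section{Fermion Chains}\label{Fer}
The Jordan--Wigner transform turns a long range hopping term into a long string of spins, so Theorem \ref{fermi} is not a special case of Theorem \ref{main}. The same proof applies, however. We go through the places where commutativity of distinct sites was used.

\medskip\noindent
{\it Proof of Theorem \ref{fermi}}

{\it Words.} Take $\sigma^1_x=c_x+c_x^*$, $\sigma_x^2=i(c_x^*-c_x)$ and $\sigma^3_x=2c_x^*c_x-1$. A word is an ordered product of these at distinct sites, multiplied by a phase which makes it selfadjoint. Only even words occur in $H$. An even word $P$ equals $\pm P_BP_{B^c}$ with two even factors, or $\pm iP_BP_{B^c}$ with two odd factors. We keep these phases in all expansions. Odd words have expectation zero, so odd factors are always centered. In particular the operator $h$ of Section \ref{Ann} is even, and $P-P^\sharp$ is a sum of even elements of single layers.

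{\it Section \ref{LR}.} Let $E_Y$ be the trace preserving conditional expectation of $\A^F_B$ onto $\A^F_{B\setminus Y}$. It deletes the words meeting $Y$, so again $E_Y=\prod_{x\in Y}E_x$. For $Q$ and $A$ of definite parity, (\ref{b1}) holds with the graded commutator. For even $Q$ it holds as written. Thus Proposition \ref{lr} is unchanged for even $\Phi(X)$.

{\it Section \ref{Ann}.} In each use of Lemma \ref{conc}, all $f_y$ have the same parity. If they are even, the proof is unchanged. If they are odd, they anticommute, so $F^2=\sum_yf_y^2\leq\nu(F)^2$ and the conclusion is immediate.

Let $A\in\A^F_B$ have definite parity, and let $T\in\A^F_{B^c}$ have the parity of $Q_B$. Then $[Q_BT,A]$ is, up to sign, the graded commutator of $Q_B$ and $A$ multiplied on the right by $T$. Hence (\ref{c3}) holds for such $A$. Proposition \ref{ann} follows, and $b_P$ has the parity of $P$. If $P$ and $T=T^*\in\A^F_{B^c}$ are odd, we expand $(\lambda b_P\mp iT)^*(\lambda b_P\mp iT)\geq0$ and obtain
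$$\pm iPT\leq\lambda\,b_P^*b_P+\lambda^{-1}T^2 .$$
This takes the place of (\ref{c6}). The operators put in $W$ in Lemma \ref{form} are then even elements of single layers.

{\it Sections \ref{Rem} and \ref{Ent}.} For $j<q$ let $\Gamma_j=\prod_{x\in B_j}(1-2c_x^*c_x)$. Let $Q_\pm$ be the even and odd parts of $Q$. The maps
$$Q\mapsto Q_++\Gamma_0\cdots\Gamma_{j-1}Q_-,\qquad Q\in\A^F_{B_j},\quad0\leq j\leq q,$$
are $*$-homomorphisms with commuting ranges. They define a factorization $\HH=\HH_0\otimes\dots\otimes\HH_q$ in which $\A^F_I$ is the full matrix algebra of $\HH_0$. An even element of $\A^F_{B_j}$ acts on $\HH_j$. A product of odd elements of $\A^F_{B_{j-1}}$ and $\A^F_{B_j}$ is a product operator on $\HH_{j-1}\otimes\HH_j$, because the two strings cancel except for $\Gamma_{j-1}$. So Proposition \ref{cut} holds. The entropy estimate of Section \ref{Ent} uses only that proposition and the gap, and gives $S(\varphi_I)\leq C$.

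Finally, for a $\Theta$ invariant pure state of $\A^F$ with bounded entanglement entropy, the von Neumann algebras of the two half chains are of type I, by \cite[Sections 1 and 5]{M2}.
{\it End of Proof of Theorem \ref{fermi}.}

\end{document}
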